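# Small cross-characteristic representations of finite classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite symplectic, unitary or orthogonal group. In every non-defining characteristic, we classify the irreducible representations of $G$ of dimension up to $|G|^{1/4-o(1)}$. They correspond bijectively to the irreducible representations of smaller classical groups, and the correspondence preserves decomposition numbers. This is the modular form of the Gurevich–Howe exhaustion conjecture. As an application, we prove the gap theorem for orthogonal and spin groups with no restriction on the field or on the non-defining characteristic.

## 1. Introduction

### Previous results

Let $G$ be a classical group over $\mathbb F_q$, where $q$ is a power of $p$. Let $k$ be an algebraically closed field of characteristic $\ell\ne p$. A long-standing problem, motivated by the study of maximal subgroups, is to classify the irreducible $kG$-modules of small dimension; see the survey [Ti].

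For $\ell>0$, the standard goal has been a *gap theorem*: a classification up to roughly the square of the smallest nontrivial dimension. Such theorems are known for linear groups [GT1, BK], unitary groups [HM, GMST] and symplectic groups [GMST, GT2].

For orthogonal groups, the best result I know is that of Magaard and Malle [MM]. It requires $q$ odd and $\ell\ge5$, and covers:

- $\mathrm{Spin}^\pm_{2h}(q)$, $h\ge6$, in dimensions below $q^{4h-10}-q^{h+4}$, provided $\ell\nmid q+1$;
- $\mathrm{Spin}_{2h+1}(q)$, $h\ge5$, in dimensions below $(q^{4h-8}-q^{2h})/2$, provided the order of $q$ modulo $\ell$ is odd or exceeds $h/2$.

Much more is known for $\ell=0$ [Ng, GLT]. Gurevich and Howe [GH] organised the small complex representations by *rank*. They constructed representations of each low rank by an *eta correspondence* and conjectured that there are no others. Kriz [Kr] proves this for symplectic groups with $q$ odd, using Lusztig's classification. See also [Pa], and the results of Guralnick, Larsen and Tiep for other types cited in [Kr]. The new content of the present paper is the case $\ell>0$.

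### Notation

Let $V$ be a nondegenerate symplectic, hermitian or quadratic space of dimension $m$ and Witt index $n\ge2$. Its field $E$ is $\mathbb F_{q^2}$ in the hermitian case and $\mathbb F_q$ otherwise. Rank and nondegeneracy of a quadratic form always refer to its polar form.

Write $I(V)$ for the isometry group, and $G=G(V)$ for $\mathrm{Sp}(V)$, $\mathrm{SU}(V)$ or $\Omega(V)$. For even $q$, $\Omega$ is the kernel of the Dickson invariant. All modules are finite-dimensional.

For a totally singular subspace $X$, let $Z_X\le G$ be the group of isometries fixing $X^\perp$ pointwise. It is an abelian $p$-group, naturally a group of 2-tensors on $X$. Fix a nontrivial additive character $\psi$ of $\mathbb F_q$. The characters of $Z_X$ are then identified with *forms* on $X$, as in the table. The last two columns give the isometry group $H_\beta$ of a nondegenerate form $\beta$ of dimension $r$, and a function used below.

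| $V$ | tensors in $Z_X$ | forms on $X$ | $H_\beta$ | $f(t)$ |
|---|---|---|---|---|
| symplectic | symmetric | quadratic | $\mathrm O_r(q)$, any type | $t(m-t+1)/2$ |
| hermitian | skew-hermitian | hermitian | $\mathrm{GU}_r(q)$ | $t(m-t)$ |
| quadratic | alternating | alternating | $\mathrm{Sp}_r(q)$ | $t(m-t-1)/2$ |

If $X\subseteq Y$, then $Z_X\le Z_Y$, and restriction of characters is restriction of forms.

For a $kG$-module $M$, let $M_{Y,\gamma}$ be the $\gamma$-eigenspace of $Z_Y$. It is the image of the averaging idempotent
$$e_{Y,\gamma}=|Z_Y|^{-1}\sum_{z\in Z_Y}\gamma(z)^{-1}z.$$
We say that $\gamma$ *occurs* in $M$ if $M_{Y,\gamma}\neq0$. The *rank* of $M$ is the largest rank of a form occurring in it.

Call $r\geq 0$ *stable* if either

- $r\le n-2$, or
- $r=n-1$, and $G$ is symplectic with $q$ odd or unitary with $q>2$.

Ranks are even for orthogonal groups and for symplectic groups with $q$ even. So, except in $\mathrm{SU}_m(2)$, every possible rank but the largest is stable.

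### New results

**Theorem A.** *Let $r$ be stable. For every $q$ and every $\ell\ne p$ there is a bijection*
$$\bigsqcup_\beta \mathrm{Irr}_k(H_\beta)\longrightarrow\{\text{irreducible $kG$-modules of rank } r\},\qquad \sigma\mapsto\eta_\beta(\sigma),$$
*where $\beta$ runs over the isometry classes of nondegenerate forms of dimension $r$. It has the following properties.*

1. *Let $\omega_\beta$ be the Weil module of $G\times H_\beta$, constructed in §4. Then $\eta_\beta(\sigma)$ is the unique composition factor of rank $r$ of the coinvariant module $(\omega_\beta\otimes\sigma)_{H_\beta}$.*
2. *Let $\ell>0$ and $\chi\in\mathrm{Irr}_{\mathbb C}(H_\beta)$. The decomposition numbers satisfy*
$$d_{\eta_\beta(\chi),\,\eta_\beta(\sigma)}=d_{\chi,\sigma}.$$
*Every other modular constituent of $\eta_\beta(\chi)$ has rank less than $r$.*

Put $\pi_t=\prod_{i=0}^{t-1}(1-|E|^{i-n})$.

**Theorem B.**

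1. *A nonzero $kG$-module of rank $t$ has dimension greater than $q^{f(t)}/11$. Hence Theorem A classifies all irreducible modules of dimension at most $q^{f(n-1)}/11$. This bound is $|G|^{1/4-o(1)}$ as $m\to\infty$.*
2. *For stable $r$,*
$$0\le \dim\eta_\beta(\sigma)-\pi_r\frac{|V|^{r/2}\dim\sigma}{|H_\beta|}\le(1-\pi_r)|V|^{r/2}.$$

For fixed $q$, this extends the range of the classification from $q^{O(m)}$ to $q^{cm^2}$, for a constant $c>0$. By comparison, every irreducible module has dimension at most $|G|^{1/2}$.

**Theorem C.** *Let $V$ be quadratic with $n\ge4$, and let $q$ and $\ell\ne p$ be arbitrary. Put $c_m=1$ for $m\ge13$, $c_m=4/5$ for $m=11,12$, and $c_m=1/4$ for $m\le10$.*

*Every nontrivial irreducible $k\,\mathrm{Spin}(V)$-module of dimension at most $c_mq^{2m-10}$ factors through $\Omega(V)$ and is $\eta(\sigma)$ for a unique $\sigma\in\mathrm{Irr}_k(\mathrm{SL}_2(q))$.*

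*Either $\eta(\sigma)$ is a composition factor of the permutation module $\Pi$ on singular points, or its dimension is given below. Here $\hat\sigma$ is an ordinary character lifting $\sigma$, and $\kappa$ is $1$ if $\ell\mid q+1$ and $0$ otherwise.*

| $V$ | $\hat\sigma$ | $\dim\eta(\sigma)$ |
|---|---|---|
| $m=2h$, type $\epsilon$ | principal series, degree $q+1$ or $\frac{q+1}2$ | $\frac{(q^h-\epsilon)(q^{h-1}+\epsilon)}{q^2-1}\dim\sigma$ |
| $m=2h$, type $\epsilon$ | cuspidal, degree $q-1$ or $\frac{q-1}2$ | $\frac{(q^h-\epsilon)(q^{h-1}-\epsilon)}{q^2-1}\dim\sigma$ |
| $m=2n+1$ | the two cuspidals of degree $\frac{q-1}2$ | $\frac{(q^n-1)(q^n-q)}{2(q+1)}$ and $\frac{(q^n+1)(q^n+q)}{2(q+1)}-\kappa$ |
| $m=2n+1$ | any other | $\frac{q^{2n}-1}{q^2-1}\dim\sigma$ |

The composition factors of $\Pi$ and their dimensions were determined by Liebeck [Lie] and Sin–Tiep [ST].

Theorem C removes all the restrictions on $q$ and $\ell$ in [MM]. Its bound is also larger than theirs, except when $m=12$. For fixed $q$ and $m\to\infty$, the bound is sharp up to the factor $(1-q^{-2})^{-1}(1-q^{-4})^{-1}$, by Theorem B(2) with $r=4$.

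### Method

The starting point is the minimality argument of Hall and Nguyen [HN, Proposition 3.1], which follows Liebeck. They average a vector of a permutation module over unipotent subgroups, whose orders are invertible in $k$. This shows that every nontrivial submodule contains a canonical "graph submodule". They then compare different permutation modules through these minimal pieces.

We apply such averaging to an arbitrary module of low rank. Proposition 4 shows that the averaged piece controls the submodule it generates. This lets us compare any irreducible module with a Weil module.

The notion of rank and the factorisation in Lemma 2 go back to Howe [Ho] and Li [Li] over local fields; see also [GMST]. The existence argument in §4 is essentially that of [GH]. The new step is Proposition 4. No Deligne–Lusztig theory is used.

## 2. Eigenspaces

Let $X$ be totally singular of dimension $r$, with a nondegenerate form $\beta$. Put $H=H_\beta$. Write $V=(X\oplus X^*)\perp V_0$ with $X^*$ totally singular.

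Let $N_X$ be the group of isometries trivial on $X$ and on $X^\perp/X$. The stabiliser of $(X,\beta)$ in $I(V)$ is
$$\tilde P=N_X\rtimes(H\times I(V_0)).$$

The group $Z_X$ is central in $N_X$, with quotient $\mathrm{Hom}(V_0,X)$. The commutator pairing followed by $\beta$ is nondegenerate, since it is given by the tensor product of the sesquilinear forms on $X$ and $V_0$. So $N_X$ has a unique irreducible module $\rho$ lying over $\beta$, and $\dim\rho=|V_0|^{r/2}$.

Let $Y\subseteq V_0$ be totally singular. For $\varphi\in\mathrm{Hom}(Y,X)$, let $\gamma_\varphi$ be the pullback of $\beta$ to $X\oplus Y$ under $x+y\mapsto x+\varphi(y)$. Every form on $X\oplus Y$ extending $\beta$ is uniquely
$$\gamma_\varphi+\delta,\qquad \delta\text{ a form on }(X\oplus Y)/X\cong Y. \tag{1}$$
Its rank is $r+\operatorname{rank}\delta$. The group $N_X$ fixes $\delta$ and permutes the maps $\varphi$ transitively.

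The first lemma is a version of the Weil representation. We include a proof to cover even $q$.

**Lemma 1.** *The module $\rho$ extends to $\tilde P$ so that, for every totally singular $Y\subseteq V_0$, the forms on $X\oplus Y$ occurring in $\rho$ are exactly the $\gamma_\varphi$. They occur with equal multiplicities. If $V_0$ has Witt index at least $3$, every extension has this property.*

*Proof.* It suffices to construct the extension in characteristic zero and reduce modulo $\ell$. The obstruction to extending $\rho$ is a class $c\in H^2(\Lambda,\mathbb C^\times)$, where $\Lambda=H\times I(V_0)$. It is the class of the projective action of $\Lambda$ on $\rho$. It is killed by $\dim\rho$, a power of $p$. We may assume $V_0\neq0$.

*Suppose that $q$ is odd or $V$ is hermitian.* Then $I(V_0)$ contains a scalar $t\ne1$. Let $\tilde t$ be an operator of finite order on $\rho$ representing $t$. The operators $\rho(u)$, with $u$ running over representatives of $N_X/Z_X$, form a basis of $\mathrm{End}(\rho)$, and $t$ fixes only the trivial coset. Therefore
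$$\operatorname{tr}(\tilde t)\operatorname{tr}(\tilde t^{-1})=1.$$

The operators representing $\Lambda$ commute with $\tilde t$ up to scalars. Since $\operatorname{tr}\tilde t\ne0$, they commute with it exactly, and so preserve its eigenspaces. Since $\operatorname{tr}\tilde t$ is an algebraic unit, some eigenspace has dimension prime to $p$. That dimension kills $c$, so $c=0$.

*Suppose that $q$ is even and $V$ is not hermitian.* It suffices to extend $\rho$ to $N_X\rtimes D$, where $D$ is a Sylow 2-subgroup of $\Lambda$. We find a $D$-stable subgroup $A$ with $Z_X\le A\le N_X$ and index $\dim\rho$, together with a $D$-invariant linear character of $A$ extending $\beta$. Induction from $A\rtimes D$ then gives the extension.

- If $V$ is symplectic, $D$ fixes a Lagrangian $R\subseteq V_0$. Take $A=N_X\cap Z_{X\oplus R}$, with the character $\gamma_0$.
- If $V$ is quadratic, $D$ fixes a Lagrangian $X_1$ of $(X,\beta)$. The group $A_1=\{u\in N_X:(u-1)V\subseteq X_1+V_0\}$ maps onto $\mathrm{Hom}(V_0,X_1)$, as the Siegel transformations show. It meets $Z_X$ in $Z_{X_1}$, on which $\beta$ is trivial. Take $A=A_1Z_X$, with the extension of $\beta$ that is trivial on $A_1$.

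Now take any extension. By irreducibility over $N_X$, a single $\delta$ occurs in (1), and all $\varphi$ occur equally often. If $Y$ is maximal, $\delta$ is therefore $\mathrm{GL}(Y)$-invariant. When $\dim Y\ge3$, this forces $\delta=0$. Smaller $Y$ follow by restriction.

If $V_0$ has Witt index less than $3$, add to it a hyperbolic space $T\oplus T^*$ with $\dim T=3$. In an extension for the larger space, take the eigenspace of $(X\oplus T,\gamma_0)$. It is $\tilde P$-stable of dimension $|V_0|^{r/2}$, so it extends $\rho$. It inherits the required property. ∎

**From now until the end of §4, $r$ is stable.** Since $V_0$ contains a hyperbolic plane, $I(V)=G\cdot I(V_0)$ and $G\cap I(V_0)=G(V_0)$. By Witt's theorem, $G$ is transitive on pairs isometric to $(X,\beta)$. Moreover, $P=G\cap\tilde P$ satisfies
$$P/N_XG(V_0)\cong H.$$

A pair $(Y,\gamma)$, with $Y\subseteq V$ totally singular, has *type $\beta$* if $\gamma$ is the orthogonal sum of a copy of $\beta$ and a zero form.

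For a $kG$-module $M$, put $\Phi_\beta(M)=\mathrm{Hom}_{N_X}(\rho,M)$. This functor is exact, because $N_X$ is a $p$-group. As $P$-modules,
$$M_{X,\beta}\cong\rho\otimes\Phi_\beta(M). \tag{2}$$

**Lemma 2.** *If $M$ has rank at most $r$, then $G(V_0)$ acts trivially on $\Phi_\beta(M)$. Thus $\Phi_\beta(M)$ is a $kH$-module. Every form that extends $\beta$ and occurs in $M$ has type $\beta$.*

*Proof.* Suppose a form $\delta$ on $Y\subseteq V_0$ occurs in $\Phi_\beta(M)$. By (2) and Lemma 1, $\gamma_0+\delta$ occurs in $M$. Hence $\operatorname{rank}\delta=0$.

If $V$ is hermitian, or symplectic with $q$ odd, it follows that the transvections of $G(V_0)$ act trivially. In the other cases, the alternating tensors in $Z_Y$ act trivially whenever $\dim Y=2$. These are the long root elements of $\Omega(V_0)$, or the short root elements of $\mathrm{Sp}(V_0)$.

In each case these elements generate $G(V_0)$. This is clear when $G(V_0)$ is quasisimple. By stability, the only other groups that arise are $\mathrm{SL}_2(3)$, $\mathrm{Sp}_4(2)$ and $\Omega_4^+(q)=\mathrm{SL}_2(q)\circ\mathrm{SL}_2(q)$, where it also holds.

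The last assertion now follows from (2) and Lemma 1. ∎

**Lemma 3.** *Let $M$ have rank at most $r$, and let $(L,\gamma)$ have type $\beta$ with $\dim L=n$. Any complement to $R=\operatorname{rad}\gamma$ in $L$ can be mapped to any other by an element of $G$ that fixes the pair $(L,\gamma)$ and acts trivially on $M_{L,\gamma}$.*

*Proof.* After conjugating, we may assume that $L=X\oplus R$, that $\gamma=\gamma_0$, and that $V_0=(R\oplus R^*)\perp V_{\rm an}$ with $V_{\rm an}$ anisotropic. Let $\mathrm{GL}(L)$ act dually on $X^*\oplus R^*$ and trivially on $V_{\rm an}$.

Put $T=\mathrm{SL}(R)$ if $\dim R\ge2$, and $T=\mathbb F_q^\times\le\mathrm{GL}(R)$ if $\dim R=1$. Then $T\le G(V_0)$. Also $\sum_{t\in T}(t-1)R=R$, because stability gives $q>2$ when $\dim R=1$.

By Lemmas 1 and 2,
$$M_{L,\gamma}=\rho_{L,\gamma}\otimes\Phi_\beta(M),\qquad \dim\rho_{L,\gamma}=|V_{\rm an}|^{r/2}.$$
The group $N'=N_X\cap I(X\oplus X^*\oplus V_{\rm an})$ fixes $L$ pointwise, so it acts on $\rho_{L,\gamma}$. By dimension, it acts irreducibly. Since $T$ centralises $N'$ and fixes $\gamma$, it acts by scalars on $\rho_{L,\gamma}$. By Lemma 2, it acts by scalars on $M_{L,\gamma}$.

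For $\alpha\in\mathrm{Hom}(X,R)$, define $u_\alpha\in\mathrm{SL}(L)\le G$ by $x+y\mapsto x+\alpha(x)+y$. It fixes $\gamma$. The commutators $tu_\alpha t^{-1}u_\alpha^{-1}=u_{(t-1)\alpha}$ act trivially on $M_{L,\gamma}$. They generate all the $u_\alpha$, and the $u_\alpha$ permute the complements to $R$ transitively. ∎

## 3. The averaged piece controls the submodule

**Proposition 4.** *Let $M$ have rank at most $r$, and let $S$ be a $P$-submodule of $M_{X,\beta}$. Then*
$$e_{X,\beta}\,(kG\cdot S)=S.$$

*Proof.* **Step 1: transporting $S$.** For $(X',\beta')=g(X,\beta)$ with $g\in G$, put $S_{X',\beta'}=gS$. This does not depend on $g$.

For any pair $(Y,\gamma)$ of type $\beta$, choose a complement $X'$ to $\operatorname{rad}\gamma$ and put
$$S_{Y,\gamma}=S_{X',\gamma|X'}\cap M_{Y,\gamma}.$$

Let $L\supseteq Y$ be a maximal totally singular subspace. The group $Z_L$ fixes $X'$ pointwise, so it preserves $S_{X',\gamma|X'}$. Decomposing under $Z_L$, with the same $X'$ throughout, gives
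$$S_{Y,\gamma}=\bigoplus_{\gamma_1}S_{L,\gamma_1},\qquad e_{Y,\gamma}=\sum_{\gamma_1}e_{L,\gamma_1}\quad\text{on }M. \tag{3}$$
Here $\gamma_1$ runs over the extensions of $\gamma$ of type $\beta$. By Lemma 2, no other extension occurs in $M$.

By Lemma 3, $S_{L,\gamma_1}$ does not depend on $X'$. By (3), neither does $S_{Y,\gamma}$.

**Step 2: a reduction rule.** Let $a=(L,\gamma)$ and $b=(L',\gamma')$ have type $\beta$, with $L$ and $L'$ maximal. Call $(a,b)$ *good* if $e_bS_a\subseteq S_b$.

It suffices to show that every $(a,b)$ is good. Indeed, (3) then gives $e_{X,\beta}\,gS\subseteq S$ for all $g\in G$.

We use the following rule.

> **(R)** Let $Y$ be a hyperplane of $L$ not containing $\operatorname{rad}\gamma$, and let $L_1\supset Y$ be maximal totally singular. Suppose $(a_1,b)$ is good for every $a_1=(L_1,\gamma_1)$ of type $\beta$ with $\gamma_1|Y=\gamma|Y$. Then $(a,b)$ is good.

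This holds because $(Y,\gamma|Y)$ has type $\beta$, so that $S_a\subseteq S_{Y,\gamma|Y}=\bigoplus S_{a_1}$.

The same rule holds in the second variable. With the corresponding notation,
$$e_bS_a=e_b\,e_{Y',\gamma'|Y'}S_a\subseteq e_b\sum_{b_1}e_{b_1}S_a\subseteq e_bS_{Y',\gamma'|Y'}=S_b.$$

Define the *distance* between $L$ and $L'$ to be $j=n-\dim K$, where $K=L\cap L'$. The pairing between $L/K$ and $L'/K$ is perfect. This gives a geometric fact.

> **(D)** If $Y$ is a hyperplane of $L$ containing $K$, then $Y+(Y^\perp\cap L')$ is a maximal totally singular subspace at distance $j-1$ from $L'$.

**Step 3: induction on the distance.** If $j=0$, then $e_b$ acts on $S_a$ as $1$ when $a=b$ and as $0$ otherwise. So $(a,b)$ is good.

Let $j\ge1$, and assume that all pairs at smaller distance are good. Put $R=\operatorname{rad}\gamma$ and $R'=\operatorname{rad}\gamma'$. Both are nonzero, since $r<n$.

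*Case 1: $R\not\subseteq K$ or $R'\not\subseteq K$.* Suppose $R\not\subseteq K$. Choose a hyperplane of $L$ containing $K$ but not $R$, and apply (D), (R) and the induction hypothesis. If $R'\not\subseteq K$, do the same in the second variable.

*Case 2: $R+R'\subseteq K$.* We move one step away from $L'$ and return by a different route.

Choose nonzero $y\in R$ and $y'\in R'$, and a hyperplane $Y$ of $L$ containing neither. Such a hyperplane exists over every field. Choose a maximal totally singular $L_1\ne L$ containing $Y$.

We have $y'\notin L_1$, since otherwise $L_1=Y+\langle y'\rangle=L$. By maximality, $L_1$ is not orthogonal to $y'$. Hence
$$L_1\cap y'^\perp=Y. \tag{4}$$
As $L'\subseteq y'^\perp$, it follows that $K_1:=L_1\cap L'$ equals $Y\cap K$. So $\dim L_1/K_1=j+1$.

By (R), it suffices to show that $(a_1,b)$ is good for each $a_1=(L_1,\gamma_1)$ of type $\beta$ extending $\gamma|Y$. Both $\gamma_1$ and $\gamma|Y$ have rank $r$, so there is a vector $z\in\operatorname{rad}\gamma_1\setminus Y$.

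Exactly $|E|^j\ge2$ hyperplanes of $L_1$ contain $K_1$ and miss $z$. Choose one of them, $Y_1$, different from $Y$. By (D),
$$L_2=Y_1+(Y_1^\perp\cap L')$$
is at distance $j$ from $L'$.

By (4), $y'$ is not orthogonal to $Y_1$. Hence $y'\notin L_2$, and $R'\not\subseteq L_2\cap L'$. So Case 1 shows that $(a_2,b)$ is good for every $a_2=(L_2,\gamma_2)$ of type $\beta$. Rule (R), applied to $Y_1\subset L_1$, now shows that $(a_1,b)$ is good. ∎

## 4. Proof of Theorem A

Write $\Phi=\Phi_\beta$ and $e=e_{X,\beta}$. By (2), the $P$-submodules of $eM$ correspond to the $H$-submodules of $\Phi(M)$ whenever $M$ has rank at most $r$.

**Irreducibility.** Let $M$ be irreducible of rank $r$. Restrict an occurring form of rank $r$ to a complement of its radical. This shows that $\Phi_\beta(M)\ne0$ for some $\beta$.

If $S$ is a nonzero $P$-submodule of $eM$, then $kG\cdot S=M$, so $S=eM$ by Proposition 4. Hence $\Phi(M)$ is irreducible.

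**Uniqueness.** Let $M_1,M_2$ be irreducible of rank $r$, with $\Phi(M_1)\cong\Phi(M_2)\ne0$. Let $S\subset e(M_1\oplus M_2)$ be the graph of a $P$-isomorphism $eM_1\to eM_2$.

By Proposition 4, $kG\cdot S$ is a proper submodule of $M_1\oplus M_2$. It projects onto both summands. Therefore $M_1\cong M_2$.

**Existence.** Let $(W,\beta)$ be a copy of $(X,\beta)$. Apply Lemma 1 to the subspace $W$ of $(W\oplus W^*)\perp V$, and restrict the resulting module to $G\times H$. This is the Weil module $\omega=\omega_\beta$. It has dimension $|V|^{r/2}$.

For each totally singular $Y\subseteq V$, Lemma 1 gives
$$\omega=\bigoplus_{\varphi\in\mathrm{Hom}(Y,W)}\omega^\varphi. \tag{5}$$
The summands have equal dimension, and $Z_Y$ acts on $\omega^\varphi$ by $\varphi^*\beta$. So $\omega$ has rank $r$, and every form of rank $r$ occurring in it has type $\beta$.

Take $Y=X$. Then $e\omega$ is the sum of the $\omega^\varphi$ over the isometries $\varphi:X\to W$. Each of these is $N_X$-stable of dimension $|V_0|^{r/2}$, and hence is isomorphic to $\rho$ over $N_X$.

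Thus $\Phi(\omega)$ is a sum of lines indexed by $H$, which $H\times H$ permutes by left and right translation. It is therefore induced from a linear character of the diagonal subgroup. Twist $\rho$ by a linear character of $H$ to make this character trivial; this preserves the property in Lemma 1. We make all these choices in characteristic zero and then reduce modulo $\ell$. The result is
$$\Phi(\omega)\cong kH\quad\text{as a permutation module for }H\times H. \tag{6}$$

By exactness, $\Phi((\omega\otimes\sigma)_H)\cong\sigma$. If $\sigma$ is irreducible, exactly one composition factor of $(\omega\otimes\sigma)_H$ is not killed by $\Phi$. Call it $\eta_\beta(\sigma)$.

By (5), $\Phi_{\beta'}(\omega)=0$ for every other class $\beta'$ of dimension $r$. So the other composition factors have smaller rank, and $\eta_\beta(\sigma)$ determines $\beta$. This proves the bijection and part (1).

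**Decomposition numbers.** For every $M$ of rank at most $r$, exactness now gives
$$[M:\eta_\beta(\sigma)]=[\Phi_\beta(M):\sigma]. \tag{7}$$

Let $M$ be a reduction of $\eta_\beta(\chi)$ modulo $\ell$. Averaging over a $p$-group commutes with reduction. So the same forms occur in $M$ as in $\eta_\beta(\chi)$, and $eM$ is a reduction of $\rho\otimes\chi$.

The $P$-modules $\rho\otimes\sigma$, for $\sigma\in\mathrm{Irr}_k(H)$, are irreducible and pairwise non-isomorphic. Hence $[\Phi_\beta(M):\sigma]=d_{\chi,\sigma}$, and (7) gives part (2). ∎

## 5. Proof of Theorem B

**(1)** Let $M$ have rank $t$, not necessarily stable. Choose a form $\gamma$ of rank $t$ occurring on a maximal totally singular subspace $L$. Let $\beta$ be its restriction to a complement of its radical.

The group $N'$ in the proof of Lemma 3 acts on $M_{L,\gamma}$, lying over $\beta$. So $\dim M_{L,\gamma}\ge|V_{\rm an}|^{t/2}$.

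Counting surjections from $L$ onto the space of $\beta$ shows that $L$ carries exactly $\pi_t|E|^{nt}/|H_\beta|$ forms of type $\beta$. They form one $\mathrm{GL}(L)$-orbit.

The form $\gamma$ has type $\beta$ unless it is a quadratic form in characteristic 2 that is nonzero on its radical. In that case $t<n$, and the orbit of $\gamma$ is at least as large. Indeed, all such forms of rank $t$ are equivalent, and for each polar form they account for $q^n-q^t\ge q^t$ of the $q^n$ quadratic forms.

The stabiliser of $L$ in $G$ induces a group containing $\mathrm{SL}(L)$, and all of $\mathrm{GL}(L)$ if $V$ is symplectic. So it is transitive on the $\mathrm{GL}(L)$-orbit of $\gamma$ when $t<n$.

When $t=n$, that orbit splits into at most $\gcd(2,q-1)$ equal parts. For $\Omega$, this is because all square determinants are induced. For $\mathrm{SU}$, all determinants in $\mathbb F_q^\times$ are induced, and $H_\beta$ supplies those of norm one.

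Put $\iota_t=2$ if $t=n$ and $q$ is odd, and $\iota_t=1$ otherwise. We have shown that
$$\dim M\ge\frac{\pi_t\,|V|^{t/2}}{\iota_t\,|H_\beta|}. \tag{8}$$

Now $\prod_{i\ge1}(1-2^{-i})>0.28$ and $\prod_{i\ge1}(1-3^{-i})>0.56$, so $\pi_t/\iota_t>0.28$. The order formulas give $|H_\beta|\le3q^{\dim H_\beta}$, where $\dim H_\beta$ is the dimension of the algebraic group. Also $|V|^{t/2}=q^{f(t)+\dim H_\beta}$. Hence $\dim M>q^{f(t)}/11$.

The function $f$ is nondecreasing on $\{0,\dots,n\}$. So a module of dimension at most $q^{f(n-1)}/11$ has rank at most $n-2$, which is stable. Finally, $f(n-1)/\log_q|G|\to1/4$ as $m\to\infty$.

**(2)** By (2) and Lemma 1, each form of type $\beta$ on $L$ occurs in $\eta_\beta(\sigma)$ with multiplicity $|V_{\rm an}|^{r/2}\dim\sigma$. These forms contribute the main term.

Since $\eta_\beta(\sigma)$ is a composition factor of $\omega$, the remaining forms contribute at most the total dimension of the $\omega^\varphi$ with $\varphi:L\to W$ not surjective. This is $(1-\pi_r)|V|^{r/2}$. ∎

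## 6. Proof of Theorem C

Let $Q$ be the quadratic form on $V$, and put $d=\dim V_{\rm an}=m-2n$.

### Passing to the spin group

For even $q$, the spin group is $\Omega(V)$. For odd $q$, every $p$-subgroup of $\Omega(V)$ lifts uniquely to a $p$-subgroup of $\mathrm{Spin}(V)$. So rank is defined for $\mathrm{Spin}(V)$-modules, and (8) holds for them.

Let $M$ be an irreducible $\mathrm{Spin}(V)$-module of stable rank, with $\Phi_\beta(M)\ne0$. The proof of Lemma 2 shows that the lifted long root elements of $\Omega(V_0)$ act trivially on $\Phi_\beta(M)$. They generate $\mathrm{Spin}(V_0)$, which contains the kernel of $\mathrm{Spin}(V)\to\Omega(V)$. By (2), this central kernel acts trivially on $M_{X,\beta}\neq 0$, and hence on $M$.

### The gap

The ranks $0$ and $2$ are stable. By Theorem A, they give the trivial module and the modules $\eta(\sigma)$ with $\sigma\in\mathrm{Irr}_k(\mathrm{SL}_2(q))$.

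For even $t$ with $4\le t\le n$, let $b_t$ be the right side of (8). Then
$$\frac{b_4}{q^{2m-10}}=\frac{\prod_{i=0}^3(1-q^{i-n})}{\iota_4(1-q^{-2})(1-q^{-4})}.$$
This exceeds $1$ for $n\ge6$, exceeds $4/5$ for $n=5$, and exceeds $1/4$ for $n=4$. Moreover,
$$\frac{b_{t+2}}{b_t}>\frac{q^{d-2}(q^{n-t}-1)(q^{n-t-1}-1)}{\iota_{t+2}}.$$
The right side exceeds $5$ if $n-t\ge3$, and is at least $\frac34q^d$ if $n-t=2$.

So $b_t\ge b_4$ for all $t\geq4$, unless $(n,d)=(6,0)$. In that case $m=12$, and
$$b_6=q^{14}\,\frac{q-1}{\iota_6}\,(1-q^{-3})(1-q^{-5})>\tfrac45q^{14}.$$
This proves the first assertion of Theorem C.

### The dimensions

Now $H=\mathrm{SL}_2(q)$. Let $B$ be a Borel subgroup, with unipotent radical $U$. Let $\lambda$ be the quadratic character of $B/U$ if $m$ is odd, and the trivial character if $m$ is even. Put $C=\mathrm{Ind}_B^H\lambda$, a self-dual module.

We use the standard character table and decomposition numbers of $H$ [Bo, Bu]. In particular, every irreducible $\ell$-Brauer character of $H$ lifts to an ordinary character.

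We take for $\omega$ the classical Schrödinger model on functions $V\to k$. It has the following standard properties [We, Ta].

- The elements of $U$ act by multiplication by the functions $\psi(bQ)$, $b\in\mathbb F_q$. The diagonal torus acts by dilations twisted by $\lambda$. A Weyl element acts by a multiple of the Fourier transform.
- The construction takes orthogonal sums to tensor products. A hyperbolic plane gives the permutation module $k[W]$, where $W=\mathbb F_q^2$.
- Let $\omega_{\rm an}$ be the $H$-module attached to $V_{\rm an}$. If $d=1$, its ordinary character is $\xi+\zeta$. Here $\xi$ is a constituent of $\mathrm{Ind}_B^H\lambda$ of degree $(q+1)/2$, and $\zeta$ is cuspidal of degree $(q-1)/2$.
- If $d=2$, the norm-one group $T\le\mathbb F_{q^2}^\times$ acts on $\omega_{\rm an}$ and commutes with $H$. In characteristic zero, its trivial eigenspace affords the Steinberg character $\mathrm{St}$. For $\theta\ne1$, its $\theta$-eigenspace affords the cuspidal character of degree $q-1$ attached to $\theta^{\pm1}$. This splits into two halves when $\theta$ has order 2.

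**The composition factors of $\Pi$.** The space $\mathrm{Hom}_H(C,\omega)$ is the $\lambda$-eigenspace of $B$. It consists of the dilation-invariant functions supported on $Q^{-1}(0)$, so it is $k\oplus\Pi$ as a $G$-module.

By (6), $\Phi(\Pi)\cong C$. By (7), $\eta(\sigma)$ is a composition factor of $\Pi$ exactly when $\sigma$ is a composition factor of $C$. **Assume from now on that it is not.**

**A model for $\eta(\sigma)$.** Let $\mathrm{Nm}=\sum_{h\in H}h$, and put $J=\mathrm{Nm}(\omega\otimes\sigma)$. By (6), $\Phi(J)\cong\sigma$. So $\eta(\sigma)$ occurs once in $J$, and all other composition factors are trivial.

The group $G$ has $q+1$ orbits on $V$. Hence $\omega^G$ has a basis consisting of the delta function at $0$ and the $q$ functions $\psi(bQ)$. Up to scalars, these are the $H$-translates of the delta function. So $\omega^G\cong C$, and
$$J^G\subseteq(C\otimes\sigma)^H=0.$$

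The dual of $\omega$ is the same model with $\psi^{-1}$ in place of $\psi$, so $\omega_G\cong C$ as well. Since $J$ is a quotient of $(\omega\otimes\sigma)_H$, the space $J_G$ is a quotient of $(C\otimes\sigma)_H=0$.

Thus $J$ has no trivial submodule and no trivial quotient. Therefore $J=\eta(\sigma)$.

**A dimension formula.** As an $H$-module, $\omega\cong\omega_{\rm an}\otimes k[W^n]$. The $H$-set $W^n$ consists of one fixed point, $(q^n-1)/(q-1)$ copies of $H/U$, and $(q^n-1)(q^{n-1}-1)/(q^2-1)$ free orbits. Hence
$$\dim\eta(\sigma)=\frac{(q^n-1)(q^{n-1}-1)}{q^2-1}\,q^d\dim\sigma+\frac{q^n-1}{q-1}\,u+\nu, \tag{9}$$
where
$$u=\dim(\omega_{\rm an}\otimes\sigma)^U,\qquad \nu=\dim\mathrm{Nm}(\omega_{\rm an}\otimes\sigma).$$

The number $u$ is read off from the ordinary character table, because $U$ is a $p$-group. To find $\nu$, note that a summand of $\omega_{\rm an}$ contributes only if it has $\sigma^*$ as a submodule.

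*Case $d=0$.* Here $\omega_{\rm an}$ is trivial and $\sigma$ is not, so $\nu=0$.

*Case $d=1$.* If $\ell=2$, every composition factor of $\omega_{\rm an}$ occurs in $C$, so $\nu=0$. If $\ell\neq 2$, then $\omega_{\rm an}=\xi\oplus\zeta$ with both summands irreducible, so $\nu=0$ unless $\sigma\cong\zeta^*$. In that case, Higman's criterion gives $\nu=1$ if $\zeta$ is projective and $\nu=0$ if it is not. Since $\zeta$ has defect zero exactly when $\ell\nmid q+1$, we get $\nu=1-\kappa$.

*Case $d=2$.* Write $\omega_{\rm an}=\omega'\oplus\omega''$, where $\omega'$ is the fixed space of the $\ell'$-part of $T$ and $\omega''$ is the sum of its other eigenspaces. For $\theta\ne1$ of $\ell$-power order, the associated cuspidal character agrees with $\mathrm{St}-1$ on $\ell$-regular elements. So all composition factors of $\omega'$ occur in $C$, and $\omega'$ does not contribute.

We claim that $\omega''$ is projective. If $\ell\nmid q+1$, its ordinary constituents have defect zero. Suppose $\ell\mid q+1$. As $V_{\rm an}\perp V_{\rm an}$ is hyperbolic,
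$$\omega_{\rm an}\otimes\omega_{\rm an}\cong k[W^2]\cong k\oplus(\text{projective}).$$
The summand $\omega'\otimes\omega_{\rm an}$ has dimension $q^2(1+|T|_\ell(q-1))$. This is prime to $\ell$, so that summand is not projective. By Krull–Schmidt, $\omega''\otimes\omega_{\rm an}$ is projective. Hence so is $\omega''$, which is a summand of $\omega''\otimes\omega_{\rm an}\otimes\omega_{\rm an}$.

It follows that $\nu$ is the ordinary multiplicity of $\hat\sigma^*$ in $\omega_{\rm an}$.

The resulting values are as follows.

| $d$ | $\hat\sigma$ | $u$ | $\nu$ |
|---|---|---|---|
| 0 | principal series of degree $q+1$ | $2$ | $0$ |
| 0 | cuspidal of degree $q-1$ | $0$ | $0$ |
| 2 | principal series of degree $q+1$ | $q^2+1$ | $0$ |
| 2 | cuspidal of degree $q-1$ | $q^2-1$ | $2$ |
| 1 | $\zeta^*$ | $q-1$ | $1-\kappa$ |
| 1 | the other cuspidal of degree $(q-1)/2$ | $0$ | $0$ |
| 1 | any other | $\dim\sigma$ | $0$ |

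For $d=0,2$, the characters of degree $(q\pm1)/2$ have half the listed values. Substituting in (9) gives the table in Theorem C. ∎

**Example.** Take $q=3$, $\ell=2$ and $m$ even. The group $\mathrm{SL}_2(3)$ has three irreducible modules in characteristic 2. Their images under $\eta$ are the modules $W$, $X$, $Y$ that Hall and Nguyen found in their permutation modules [HN, Tables 1 and 2]. For $m\ge14$, Theorem C shows that there is no other nontrivial irreducible module of dimension at most $3^{2m-10}$.
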